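\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathcal T}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{On the area of quadratic Julia sets with Siegel disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Petersen and Zakeri showed that the Julia set of $e^{2\pi i\alpha}z+z^2$ has zero area when the partial quotients of $\alpha$ satisfy $\log a_n=O(\sqrt n)$. We prove that the area is zero for every Diophantine $\alpha$, and for a large class of Liouville numbers. Hence the rotation numbers giving positive area form a set of Hausdorff dimension zero. The result does not extend to all Herman numbers: we construct a Julia set of positive area whose Siegel disk is bounded by a Jordan curve through the critical point. This answers a question of Ch\'eritat in the negative.
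\end{abstract}

\maketitle

\section{Introduction}
Consider the quadratic polynomial
$$P_\alpha(z)=e^{2\pi i\alpha}z+z^2,$$
where $\alpha=[0;a_1,a_2,\cdots]$ is irrational, with approximants $p_n/q_n$. Its Julia set and filled Julia set are denoted by $J_\alpha$ and $K_\alpha$. By the theorems of Brjuno and Yoccoz \cite{Yoc95}, there is a Siegel disk $\Delta_\alpha$ about $0$ exactly when $\sum q_n^{-1}\log q_{n+1}<\infty$. We write $\B(z,r)$ for a round disk and
$$\dens_U(X):=\frac{\area(U\cap X)}{\area(U)}.$$

For $\alpha$ of bounded type, Petersen \cite{Pet} proved that $J_\alpha$ has zero area, and McMullen \cite{McM} that its dimension is less than two. By trans-quasiconformal surgery, Petersen and Zakeri \cite{PZ} obtained the following result, whose hypothesis Shen \cite{Shen} later relaxed by logarithmic factors.

\begin{theorem}\label{TPZ}
If $\log a_n=O(\sqrt n)$, then $\area(J_\alpha)=0$.
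\end{theorem}

In the other direction, Buff and Ch\'eritat \cite{BC} found Cremer and Siegel parameters with $\area(J_\alpha)>0$. One of their tools is that a perturbed Siegel disk asymptotically keeps at least half of the area of the original one. Qiao and Qu \cite{QQ21} proved this for inserted partial quotients of any size. In \cite{QQ26} they gave explicit conditions for positive area, for Cremer points and for Siegel disks whose boundary misses the critical point. The postcritical set, by contrast, always has zero area \cite{Che13,Che19,Lim}. The following questions of Ch\'eritat \cite{Ch09} are listed as open in \cite{QQ26}:
\begin{itemize}
\item For which $\alpha$ is $\area(J_\alpha)>0$?
\item In the Siegel case, is $\area(J_\alpha)>0$ equivalent to the absence of the critical point from $\partial\Delta_\alpha$?
\end{itemize}

Theorem \ref{TPZ} covers almost every $\alpha$, but it omits a set of Hausdorff dimension one. It is also far from covering the Diophantine numbers, for which $\log a_n$ may grow exponentially. Our main result is the following.

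\begin{theorem}\label{T1}
Assume that for some $k\geq1$,
\begin{equation}\label{growth}
\log^{\circ k}q_{n+1}=O(\log^{\circ k}q_n)\quad\text{as }n\to\infty,
\end{equation}
where $\log^{\circ k}$ is the $k$-th iterate of the logarithm. Then $\area(J_\alpha)=0$.
\end{theorem}

For $k=1$, (\ref{growth}) is exactly the Diophantine condition. The case $k=2$ already includes Liouville's number $\sum 10^{-m!}$.

\begin{corollary}
Every irrational $\alpha$ with $\area(J_\alpha)>0$ is a Liouville number. In particular, these $\alpha$ form a set of Hausdorff dimension zero.
\end{corollary}

Diophantine numbers belong to Herman's class \cite{Yoc02}, and a positive answer to the second question would extend Theorem \ref{T1} to that whole class. The answer is negative.

\begin{theorem}\label{T2}
There is a Herman number $\alpha$ such that $\partial\Delta_\alpha$ is a Jordan curve containing the critical point and $\area(J_\alpha)>0$.
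\end{theorem}

We do not obtain a full characterization of positive area, and we do not decide whether the absence of the critical point from $\partial\Delta_\alpha$ forces it.

Theorem \ref{T1} rests on the pseudo-Siegel disks of Dudko and Lyubich \cite{DL}. Its central step, Lemma \ref{Lstep}, is a counterpart of the density estimate of \cite{BC,QQ21} that is uniform over all rotation numbers and all levels. A large partial quotient costs only a bounded factor of area, while the surviving points become exponentially deeper. The bookkeeping of depths is modelled on Yoccoz's description of Herman numbers \cite{Yoc02}. The idea of pulling back pieces of the Siegel disk to make holes in the Julia set goes back to \cite{Pet,McM}.

\section{Applying bounded type approximation to the area of Julia sets}
In this section Theorem \ref{T1} is reduced to a uniform estimate, Proposition \ref{P1}, for \emph{eventually golden} numbers, that is, those with $a_n=1$ for all large $n$. Since $P_\alpha$ and $P_{1-\alpha}$ are conjugate by a reflection, we assume $\alpha<1/2$.

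Let $\alpha$ be eventually golden, $f:=P_\alpha$ and $\Delta:=\Delta_\alpha$. By the Douady--Ghys surgery, $\partial\Delta$ is a quasicircle through the critical point $c_0$, on which $f$ is conjugate to a rotation. Let $c_j$, $j\in\mathbb Z$, be the orbit of $c_0$ in $\partial\Delta$. Let $G$ be the Green function of $\Delta$ with pole at $0$. Green functions are always extended by zero outside their domains. Note that $G\circ f=G$ on $\ov\Delta$. Set
$$l_n:=|q_n\alpha-p_n|,\qquad b_n:=\frac{l_n}{l_{n+1}},\qquad T_n:=\sum_{m\geq n}l_m(1+\log b_m).$$
Recall that $1/2<q_{n+1}l_n<1$ and $l_{n+2}<l_n/2$. Let $\mu_n$ be the least distance between two of the points $c_{-j}$, $0\leq j<q_{n+1}$.

Given $y_0\geq6^6$, define $y_{s+1}:=\exp(y_s^{1/3})$. Then $y_{s+1}^{1/6}\geq\exp(y_s^{1/6})$, so $y_s\geq\exp^{\circ s}(1)$. Starting from $n_0:=n$, let $n_{s+1}:=m+1$, where $m\geq n_s$ is the first index with
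\begin{equation}\label{bad}
\log b_m>\sqrt{y_sl_{n_s}/l_m}.
\end{equation}
Since $\alpha$ is eventually golden, there is a first $s$ for which no such $m$ exists. We call it $w(n)$ and put $n^*:=n_{w(n)}$.

\begin{proposition}\label{P1}
For every $r_0>0$ there are $y_0\geq 6^6$, $\varepsilon>0$ and $C>1$ with the following property. Let $\alpha<1/2$ be eventually golden with $\B(0,r_0)\subset\Delta$, and let $T_n\leq\varepsilon$. Then the sets
\begin{align*}
E_n&:=\bigcup_{t\geq0}f^{-t}\{z:\dist(z,\Delta)<\varepsilon\mu_n,\ G(z)\leq T_n\},\\
F_n&:=\bigcup_{t\geq0}f^{-t}\{z:l_{n^*}/4\leq G(z)\leq CT_n\}
\end{align*}
satisfy $\area(E_n)\leq C^{w(n)+1}\area(F_n)$.
\end{proposition}

We prove this in Section \ref{S3}. Assuming it for now, we deduce Theorem \ref{T1}.

Let $\alpha$ satisfy (\ref{growth}), and put $\alpha^{(i)}:=[0;a_1,\cdots,a_i,1,1,\cdots]$ and $L:=\log^{\circ k}$. In the next two paragraphs all objects refer to $\alpha^{(i)}$, and all constants and thresholds are independent of $i$. Write $Q_n:=1/l_n$. There is $A$ such that, for large $n$ and $x$,
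$$L(Q_{n+1})\leq AL(Q_n),\qquad L(x^3)\leq AL(x).$$
By induction on $k$, $\exp^{\circ k}(AL(x))\leq\exp(x^{o(1)})$. So for large $n$,
$$\log b_n\leq Q_n^{1/8},\qquad T_n\leq Q_n^{-1/2}.$$
The Brjuno sums of the $\alpha^{(i)}$ are therefore bounded, and by \cite{Yoc95} Proposition \ref{P1} applies to all of them with the same $r_0$.

Let $n$ be large, $w:=w(n)$, $s<w$ and $m:=n_{s+1}-1$. By (\ref{bad}), $y_sQ_m/Q_{n_s}<Q_m^{1/4}$. Hence $y_s\leq Q_{n_s}$ and $Q_m\leq Q_{n_s}^3$, and so $L(Q_{n_{s+1}})\leq A^2L(Q_{n_s})$. If $w\geq1$, taking $s=w-1$ gives
$$\exp^{\circ(w-1)}(1)\leq\exp^{\circ k}\big(A^{2w}L(Q_n)\big).$$
For large $n$ this forces
\begin{equation}\label{wbound}
w(n)\leq\log^{\circ4}L(Q_n).
\end{equation}
Let $n^+$ be the first index with $Q_{n^+}\geq Q_{n^*}^3$. For large $n$,
$$CT_{n^+}<l_{n^*}/4,\qquad L(Q_{n^+})\leq A^{2w+2}L(Q_n)\leq L(Q_n)^2.$$
Fix a large $\nu_0$ and put $\nu_{j+1}:=\nu_j^+$. By the first inequality and the invariance of $G$, the sets $F_{\nu_j}\subset\B(0,2)$ are pairwise disjoint. By the second, $\log\log L(Q_{\nu_j})\leq j+O(1)$. Thus $\nu_j$ is bounded in terms of $j$, and (\ref{wbound}) gives $w(\nu_j)\leq\log\log(j+O(1))$. Proposition \ref{P1} yields
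$$\area\Big(\bigcap_{j\leq J}E_{\nu_j}\Big)\sum_{j\leq J}C^{-w(\nu_j)-1}\leq4\pi,$$
and the sum tends to infinity with $J$, uniformly in $i$. Consequently
\begin{equation}\label{small}
\lim_{N\to\infty}\ \sup_i\ \area\Big(\bigcap_{\nu_0\leq n\leq N}E_n(\alpha^{(i)})\Big)=0.
\end{equation}

By Lyubich's theorem \cite{Lyu}, the orbit of almost every $z\in J_\alpha$ tends to the postcritical set of $P_\alpha$. We claim that for such $z$ and each fixed $n\geq\nu_0$, we have $z\in E_n(\alpha^{(i)})$ for all large $i$.

First, $\mu_n(\alpha^{(i)})$ is bounded below, since otherwise the critical point of $P_\alpha$ would be periodic. Finite orbit segments depend continuously on the parameter. So there is $t$ such that, for all large $i$, the point $z_i:=P_{\alpha^{(i)}}^{t}(z)$ is within $\varepsilon\mu_n$ of the critical orbit of $P_{\alpha^{(i)}}$, and hence of its Siegel disk.

Second, $G(z_i)\to0$. Indeed, the Riemann maps of the disks $\Delta_{\alpha^{(i)}}$ subconverge to univalent maps linearizing $P_\alpha$. If $G(z_i)$ stayed away from $0$ along a subsequence, then $P_\alpha^t(z)=\lim z_i$ would lie in $\Delta_\alpha$. Since $T_n\geq l_n$ is bounded below, the claim follows.

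Fatou's lemma and (\ref{small}) now give $\area(J_\alpha)=0$. This proves Theorem \ref{T1}.

\section{The proof of Proposition \ref{P1}}\label{S3}
The proof takes four subsections. The first two control the iterates of $f$ on a pseudo-Siegel disk. The third bounds the density of $\Delta$ in it from below, and the fourth transports this bound to the points of $E_n$.

The constants $c$, $C$, and those implied by $\lesssim$, $\asymp$ and the word ``bounded'', depend only on $r_0$ and on constants already fixed. We call $n$ \emph{deep} if $T_n\leq\varepsilon$, where $\varepsilon$ is chosen last and is as small as needed. If $n$ is deep, then $l_n$ is small, $q_{n+1}$ is large, and all later levels are deep.

\subsection{\bf Pseudo-Siegel disks and their tiles}
The combinatorial length on $\partial\Delta$ is the invariant length of total mass one. Let $\mathfrak D_m$ be the partition of $\partial\Delta$ by the points $c_{-j}$, $0\leq j<q_{m+1}$. Its intervals have length $l_m$ or $l_m+l_{m+1}$. Let $\mathbb H$ be the upper half-plane and $\Psi:\mathbb H\to\C\setminus\ov\Delta$ a $2\pi$-periodic universal covering. For an interval $J\subset\partial\Delta$, let $U(J)$ be the image of the closed half-disk over a lift of $J$. It is bounded by $J$ and a hyperbolic geodesic.

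We use the a priori bounds of Dudko and Lyubich \cite[\S11]{DL}, in the form recalled in \cite[\S2.1]{DLim} and \cite[\S2]{QQ26}.

\begin{theorem}\label{TDL}
There is an absolute constant $K$ such that, for every eventually golden $\alpha$, there are Jordan domains $D_{-1}\supset D_0\supset\cdots$, equal to $\Delta$ from some index on, with the following properties.
\begin{itemize}
\item[(a)] $f$ is injective on $\ov D_{-1}$.
\item[(b)] Either $D_m=D_{m+1}$, or $\ov D_m$ is obtained from $\ov D_{m+1}$ by adding one set $U(J)$ for each $I\in\mathfrak D_m$. Here $J\subset I$ has combinatorial distance at least $10\,l_{m+1}$ from the endpoints of $I$.
\item[(c)] Each $\partial D_n$ has partitions $\T_n,\T_{n+1},\cdots$ into arcs, with mesh tending to zero. An arc of $\T_m$ is a union of at most $K$ arcs of $\T_{m+1}$, and of at least two arcs of $\T_{m+2}$. If $m\geq n$ and $I\in\mathfrak D_m$ has both endpoints on $\partial D_n$, then the corresponding arc of $\partial D_n$ belongs to $\T_m$.
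\item[(d)] The curves joining an arc of $\T_m$ to the arcs of $\T_m$ disjoint from it have extremal width at most $K$, both in $D_n$ and in $\widehat\C\setminus\ov D_n$.
\end{itemize}
\end{theorem}

Let $G_n$ be the Green function of $D_n$ with pole at $0$. Let $\chi_n:\ov{\mathbb H}\to\ov D_n\setminus\{0\}$ be a $2\pi$-periodic holomorphic covering, so that $G_n(\chi_n(\zeta))=\im\zeta$.

Fix a deep $n$ and write $D=D_n$, $\chi=\chi_n$, $q=q_{n+1}$, $l=l_n$. We call the points $c_{-j}$, $0\leq j<q$, \emph{marked}, and the arcs of $\T_n$ \emph{tiles}. For a tile $I$, let $d_I$ be its diameter and $\omega_I$ the length of a lift $\tilde I\subset\mathbb R$. We will use two combinatorial facts:
\begin{itemize}
\item[(M1)] $c_j\in\partial D$ for $|j|\leq2q$;
\item[(M2)] for $0\leq j<q+q_n$ and $n+3\leq m\leq n+5$, the points $c_{-j}$ and $c_{-j-q_m}$ bound an arc of $\T_m$.
\end{itemize}
Indeed, for every $m'\geq n$, each of these points is within combinatorial distance $3l_{m'+1}$ of an endpoint of $\mathfrak D_{m'}$, so it lies on $\partial D$ by (b). The pair in (M2) bounds an interval of $\mathfrak D_m$.

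We write $c_{-j}=\chi(x_j)$, with $x_j$ defined modulo $2\pi$. By (M1), $D$ contains no critical value of $f^t$ for $0\leq t\leq q$. So the branch $g_t$ of $f^{-t}$ fixing $0$ is univalent on $D$ and extends injectively to $\ov D$.

\begin{lemma}\label{Lchart}
Adjacent tiles have comparable $d_I$ and comparable $\omega_I$. The arcs of $\T_{n+5}$ in $I$ have lifts of length $\asymp\omega_I$. On the $c\,\omega_I$-neighborhood of $\tilde I$, the map $\chi$ extends to an embedding with bounded dilatation, which sends the points below $\mathbb R$ outside $\ov D$. The analogous statements hold for the periodic covering of $\C\setminus\ov D$.
\end{lemma}

\begin{proof}
Uniformize the two sides of $\partial D$ so that three marked points, separated by many tiles, go to the cube roots of unity. By (d), adjacent arcs of each $\T_m$ have comparable lengths on both circles. By (c), so do an arc and its parent, and lengths decay geometrically. Hence the welding homeomorphism is uniformly quasisymmetric on any five consecutive tiles.

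The Beurling--Ahlfors extension now continues each Riemann map quasiconformally across any three consecutive tiles, to a neighborhood of width comparable to their length. The points $0$ and $\infty$ are at definite spherical distance from $\partial D$. Therefore normalizing the Riemann maps at these points changes them by M\"obius maps that have bounded distortion on smaller neighborhoods of the same kind.
\end{proof}

Put $W_I(s):=\{z:\dist(z,I)<sd_I\}$. Fix $\kappa>0$ so small that $W_I(2\kappa)$ lies in the images of both embeddings and meets no tiles other than $I$ and its neighbors. Then $G_n\lesssim\omega_I$ on $W_I(2\kappa)$. For $x\in\tilde I$, quasiconformal distortion gives $|\chi(x+is\omega_I)-\chi(x)|/d_I\to0$ uniformly as $s\to0$. For fixed $s>0$ it gives
\begin{equation}\label{layer}
\dist(\chi(x+is\omega_I),\partial D)\asymp\omega_I|\chi'(x+is\omega_I)|\asymp d_I.
\end{equation}

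The local scale of level $n$ is the $1$-Lipschitz function
$$\sigma(z):=\min_I\big(\dist(z,I)+d_I\big).$$
A connected set $S$ is called \emph{small} if $\diam S\leq\tau\inf_S\sigma$. We have $\sigma\lesssim d_I$ on $W_I(\kappa)$, and $\sigma\lesssim\dist(\cdot,\partial D)$ outside $\bigcup W_I(\kappa)$. So we can fix $\tau$ such that:
\begin{itemize}
\item[(S)] a small set meeting $W_I(\kappa)$ lies in $W_I(2\kappa)$, and a small set containing a point $z\notin\bigcup W_I(\kappa)$ has diameter at most $\dist(z,\partial D)/10$.
\end{itemize}

Three consecutive tiles contain at most $N_0$ of the points $c_j$, $|j|\leq2q$, where $N_0$ is absolute. A round disk containing at most $N_0$ of these points is called \emph{admissible}. Every disk in $D$ or in some $W_I(2\kappa)$ is admissible. We write $\rho B$ for the disk concentric with $B$ and with $\rho$ times its radius.

\begin{lemma}\label{Lpull}
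If $B$ is admissible and $0\leq t\leq q$, then every component $V$ of $f^{-t}(\rho B)$ satisfies $\diam V\leq\eta(\rho)\inf_V\sigma$, where $\eta(\rho)\to0$ as $\rho\to0$.
\end{lemma}

\begin{proof}
Let $V'\supset V$ be the component of $f^{-t}(B)$. It is simply connected, and $f^t$ has degree at most $2^{N_0}$ on it. So the modulus of $V'\setminus\ov V$ tends to infinity as $\rho\to0$. Also $V'$ contains at most $N_0$ marked points, since $f^t$ maps them to distinct points $c_j\in B$ with $|j|\leq q$. But adjacent tiles have comparable diameters, so every disk $\B(z,C\sigma(z))$ contains more than $N_0$ marked points. Thus $\dist(z,\partial V')\leq C\sigma(z)$ for $z\in V$, and the lemma follows.
\end{proof}

Fix $\rho$ with $\eta(2\rho)\leq\tau$. A path is called \emph{tame} if it consists of a bounded number of pieces, the $i$-th lying in $\rho B_i$, where the $B_i$ are admissible disks of comparable radii. For $t\leq q$, any lift of a tame path by $f^t$ consists of a bounded number of small pieces. For $x\in\tilde I$ and fixed $s$, the path $\chi(x+i[0,s\omega_I])$ is tame.

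We also need a fact about the exterior of $\Delta$. The map $f:\C\setminus f^{-1}(\ov\Delta)\to\C\setminus\ov\Delta$ is a covering, and the inclusion between these domains is a homotopy equivalence. So $f^{-1}$ lifts through $\Psi$ to univalent self-maps of $\mathbb H$. Reflection and the Schwarz lemma give:
\begin{itemize}
\item[(E)] Suppose that an interval $J\subset\partial\Delta$, with lift $\tilde J$, has none of $c_1,\cdots,c_t$ in its interior. Then the branch of $f^{-t}$ sending $J$ to $g_t(J)$ lifts to a real-symmetric univalent map on $\C\setminus(\mathbb R\setminus\tilde J)$ preserving $\mathbb H$. This branch maps $U(J)$ into $U(g_t(J))$.
\end{itemize}

\begin{lemma}\label{Lintr}
Let $\gamma\subset\ov D$ be a tame path starting at a marked point $c_{-j}$. Let $0\leq t\leq q$, and let $I$ be a tile containing $c_{-j-t}$. If $\omega_I$ is small enough, then
$$g_t(\gamma)\cap\ov D\subset\chi\big(\ov{\mathbb H}\cap\B(x_{j+t},C\omega_I)\big).$$
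\end{lemma}

\begin{proof}
The set $\ov D$ is the union of $\ov\Delta$ and sets $U(J)$ for which $J$ contains no $c_i$ with $|i|\leq2q$. Then $g_t(J)$ contains no marked point. By (E), $g_t(\ov D)$ lies in the union of $\ov\Delta$ and the sets $U(I')$, $I'\in\mathfrak D_n$. So whenever $g_t(\gamma)$ leaves $\ov D$ and returns, it does so through the same tile. Replace these excursions by the tiles. This puts $g_t(\gamma)\cap\ov D$ in a connected subset of $\ov D$ covered by a bounded number of compact sets, each of which is small or is a tile.

For $z=\chi(\zeta)$ put $\lambda(z):=\im\zeta+\omega_{I'}$, where $\re\zeta\in\tilde I'$. Suppose that one of the covering sets $S$ contains $z$, and that $\lambda(z)$ is small. By (S) and Koebe's theorem, $S\cap\ov D\subset\chi(\ov{\mathbb H}\cap\B(\zeta,C\lambda(z)))$. Since adjacent tiles have comparable lengths, $\lambda\lesssim\lambda(z)$ on this set. Starting from $\lambda(c_{-j-t})\asymp\omega_I$ and applying this a bounded number of times proves the lemma.
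\end{proof}

\subsection{\bf The closest returns in the uniformizing coordinate}

\begin{lemma}\label{Lret}
There are positive constants $M$, $b_*$ and $s_0$ such that the following hold.
\begin{itemize}
\item[(a)] $\omega_I\asymp l$ for every tile $I$.
\item[(b)] If $z=\chi(\zeta)$ and $\im\zeta\geq Ml$, then $|g_{q_n}(z)-z|\lesssim l|\chi'(\zeta)|$.
\item[(c)] If $n-1$ is deep, $b_{n-1}\geq b_*$ and $Ml\leq G_n(z)\leq Ml_{n-1}$, then $|g_{q_{n-1}}(z)-z|\gtrsim\dist(z,\partial D)$.
\item[(d)] The function $u:=(g_q\circ\chi-\chi)/\chi'$ satisfies $|u|\lesssim l$ on $\{\im\zeta\geq s_0l/2\}$, and $|u(x_j+is_0l)|\gtrsim l$ for $0\leq j<q$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\omega:=\max\omega_I$. We first show that
\begin{equation}\label{almost}
G_n\circ g_t\geq G_n-C\omega\quad\text{on }D,\qquad0\leq t\leq q.
\end{equation}
Let $G'$ be the Green function of $D':=g_t(D)$ with pole at $0$. Let $m$ be its maximum on $\partial D$, attained on a tile $I$. By the maximum principle, $G'\leq G_n+m$ everywhere. So $G'\leq m+C\omega$ on $W_I(2\kappa)$, where $G'$ is subharmonic.

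By (M1), the curve $\partial D'$ passes through all marked points. In particular it joins an endpoint of $I$ to the complement of $W_I(2\kappa)$. By Beurling's estimate and a bounded chain of disks along $I$, it has harmonic measure at least $c$ in $W_I(2\kappa)\setminus\partial D'$, seen from any point of $I$. As $G'=0$ on $\partial D'$, we get $m\leq(1-c)(m+C\omega)$. Hence $m\lesssim\omega$, and (\ref{almost}) follows from $G_n=G'\circ g_t$.

(a) Let $c_{-j}$ be an endpoint of a tile of length $\omega$. Put $p:=\chi(x_j+i(C+1)\omega)$, with $C$ as in (\ref{almost}). Then $G_n(g_t(p))\geq\omega$. Apply Lemma \ref{Lintr} to the vertical path from $c_{-j}$ to $p$. It gives $\omega_I\gtrsim\omega$ for a tile $I$ containing $c_{-j-t}$; if $\omega_I$ is not small, this is trivial. Every tile, or a neighbor of it, contains such a point with $0\leq t<q$. So all $q$ tiles have comparable lengths.

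(b) and (c) Choose $M\geq1$ so that the error in (\ref{almost}) is at most $Ml/2$. On $\{\im\zeta\geq Ml\}$ we can write $g_t\circ\chi=\chi\circ H_t$, where $\im H_t\geq Ml/2$ and $H_t-\mathrm{id}$ is periodic and bounded. A point $\chi(\zeta)$ with $\im\zeta=Ml$ is joined by a tame path to a marked point $\chi(x_j)$ with $|\zeta-x_j|\lesssim l$. By Lemma \ref{Lintr},
$$H_t(\zeta)-\zeta=x_{j+t}-x_j+O(l)\pmod{2\pi}.$$

For $t=q_n$, the right side is $O(l)$ by (a). For a suitable choice of $H_t$, the maximum principle gives $|H_t-\mathrm{id}|\lesssim l$ on the whole half-plane. Koebe's theorem then gives (b).

For $t=q_{n-1}$, the point $c_{-j-t}$ always lies on the same side of $c_{-j}$, at a distance of $\asymp b_{n-1}$ tiles. If $b_*$ is large, then $\re(H_t-\mathrm{id})$ has constant sign and size $\asymp l_{n-1}$ on the line $\im\zeta=Ml$, and hence above it. So for $z$ as in (c), the hyperbolic distance in $D$ from $z$ to $g_t(z)$ is bounded below. This gives (c).

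(d) Let $I$ be the tile with endpoint $c_{-j}$ that contains $c_{-j-q}$. The arc between these two points contains the arc from $c_{-j}$ to $c_{-j-q_{n+3}}$. By (M2) and Lemma \ref{Lchart}, $|g_q(c_{-j})-c_{-j}|\asymp d_I$. By Lemma \ref{Lpull}, if $s_0$ is small, the path $\chi(x_j+i[0,s_0l])$ and its image under $g_q$ have diameters much less than this distance. With (\ref{layer}), this gives the lower bound.

If $\im\zeta=s_0l/2$, join $\chi(\zeta)$ by a tame path to an endpoint of the tile $I$ below it. This path and its image under $g_q$ have diameter $\lesssim d_I$, so $|u(\zeta)|\lesssim l$. Since $u$ is periodic and bounded near $i\infty$, the bound holds above this line too.
\end{proof}

\subsection{\bf The density of the Siegel disk in a pseudo-Siegel disk}
We now compare $D=D_n$ with $D_{n+1}$. For a marked point $c_{-j}$ of level $n$, write $c_{-j}=\chi_{n+1}(x_j')$ and define
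$$\gamma_j(s):=\chi_{n+1}(x_j'+ie^sMl_{n+1}),\qquad s\geq0.$$
By Lemma \ref{Lret}(a) at level $n+1$, consecutive points $x_j'$ are at distance $\asymp l$. For $s\leq\log b_n$, Koebe's theorem gives $|\gamma_j'(s)|\asymp\dist(\gamma_j(s),\partial D_{n+1})$.

\begin{lemma}\label{Ldepth}
The curve $\gamma_j$ has a lift $\zeta_j$ through $\chi$ such that
\begin{equation}\label{speed}
|\zeta_j(0)-x_j|\lesssim l,\qquad|\zeta_j'(s)|\lesssim l\quad\text{for }0\leq s\leq\log b_n.
\end{equation}
Moreover, $G_n-G_{n+1}\leq\delta_n:=C_0l_n(1+\log b_n)$ everywhere, for a constant $C_0\geq1$.
\end{lemma}

\begin{proof}
A path that is tame at level $n+1$ is tame at level $n$. So the first estimate follows from Lemma \ref{Lintr} with $t=0$. If $b_n<b_*$, the same lemma gives $G_n(\gamma_j(s))\lesssim l$ for all $s\leq\log b_n$.

Put $z=\gamma_j(s)$ and $\zeta=\zeta_j(s)$. The second estimate says that $\dist(z,\partial D_{n+1})\lesssim l|\chi'(\zeta)|$. If $G_n(z)\lesssim l$, this follows from $D_{n+1}\subset D$. So we may assume that $b_n\geq b_*$ and $G_n(z)\geq Ml$. Then Lemma \ref{Lret}, part (c) at level $n+1$ and part (b) at level $n$, gives
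$$\dist(z,\partial D_{n+1})\lesssim|g_{q_n}(z)-z|\lesssim l|\chi'(\zeta)|.$$

By (\ref{speed}), $G_n\lesssim l(1+\log b_n)$ at the points $\gamma_j(\log b_n)$. They lie on the curve $\{G_{n+1}=Ml\}$, with bounded hyperbolic gaps in $D_{n+1}$. By Harnack's inequality the bound holds on the whole curve. By the maximum principle it holds outside the curve, in particular outside $D_{n+1}$. Finally, $G_n-G_{n+1}$ is harmonic in $D_{n+1}$.
\end{proof}

Let $B_n(z)$ be the hyperbolic disk of $D_n$ with center $z$ and radius $R$, where the constant $R$ is fixed in the next proof. Lemma \ref{Ldepth} has the following consequence.
\begin{itemize}
\item[(C)] Let $z\in D_n$, $m\geq n$ and $\delta:=\sum_{n\leq k<m}\delta_k\leq G_n(z)/2$. Then $G_m(z)\geq G_n(z)/2$, and $B_m(z)$ is a subset of $B_n(z)$ of comparable area.
\end{itemize}
Indeed, $\delta\leq1$ and $\{G_n>\delta\}\subset D_m\subset D_n$, so the two hyperbolic densities are comparable at $z$.

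We say that a measurable set $X$ has property $\mathcal P(n,y,p)$ if
$$\dens_{B_n(z)}(X)\geq p\quad\text{whenever}\quad G_n(z)\geq yl_n.$$

\begin{lemma}\label{Lstep}
There are constants $R$, $y_*$ and $0<c\leq1$ such that, if $v:=\min(y,\log b_n)\geq y_*$, then $\mathcal P(n+1,e^{cv},p)$ implies $\mathcal P(n,y,cp)$.
\end{lemma}

\begin{proof}
Let $G_n(z)\geq yl$. If $G_n(z)\geq2\delta_n$, then $G_{n+1}(z)\geq\delta_n\geq b_nl_{n+1}$, and (C) gives the required density. Otherwise $z=\chi(x+iYl)$ with $y\leq Y\lesssim\log b_n$. Put
$$h:=\min(Y,\Lambda^{-1}\log b_n),$$
where $\Lambda\geq1$ is a constant chosen below. Then $h\asymp Y$, $h\geq v/\Lambda$, and $hl$ is small.

We claim that for every $j$,
\begin{equation}\label{climb}
\im\zeta_j(\Lambda h)>3hl.
\end{equation}
Suppose not. Since $\im\zeta_j(s)\to\infty$, the curve $\zeta_j([\Lambda h,\infty))$ contains an arc $\beta$ of diameter $\asymp hl$ in the strip $3hl\leq\im\zeta\leq4hl$. Let $\zeta\in\beta$ and $z'=\chi(\zeta)$. Lemma \ref{Lret}(b) at level $n+1$ and Koebe's theorem give
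$$|g_q(z')-z'|\lesssim\frac{l_{n+1}}{G_{n+1}(z')}\dist(z',\partial D_{n+1})\leq e^{-\Lambda h}\dist(z',\partial D)\lesssim e^{-\Lambda h}hl|\chi'(\zeta)|.$$
Thus $|u|\lesssim he^{-\Lambda h}l$ on $\beta$. Choose a point $x_k+is_0l$ whose real part is within $O(l)$ of that of a point of $\beta$. Seen from it, $\beta$ has harmonic measure $\gtrsim1/h$ in $\{\im\zeta>s_0l/2\}\setminus\beta$. The two-constants theorem and Lemma \ref{Lret}(d) give
$$1\lesssim\big(Che^{-\Lambda h}\big)^{c/h}.$$
For a large constant $\Lambda$ this fails for all $h\geq1$. This proves (\ref{climb}).

Let $S_j$ be the set of $s\in[0,\Lambda h]$ with $hl\leq\im\zeta_j(s)\leq2hl$. By (\ref{speed}) and (\ref{climb}), the curve $\zeta_j([0,\Lambda h])$ crosses this strip when $h$ is large. So $\int_{S_j}|\zeta_j'|\,ds\geq hl$, and by the Cauchy--Schwarz inequality,
\begin{equation}\label{energy}
\int_{S_j}|\zeta_j'(s)|^2\,ds\geq hl^2/\Lambda.
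\end{equation}
For $s\in S_j$, (\ref{speed}) gives $s\gtrsim h\gtrsim v$. So if $c$ is small, $X$ has density at least $p$ in $B_{n+1}(\gamma_j(s))$. Lift this disk through $\chi$ to a neighborhood of $\zeta_j(s)$. By Koebe's theorem, if $y_*$ is large in terms of $R$, the lift has diameter at most $C(R)l\leq hl/2$. It meets $\chi^{-1}(X)$ in a set of area at least $c(R)\,p\,|\zeta_j'(s)|^2$.

Take the $\asymp h$ indices $j$ with $|x_j-x|\leq hl$. By (\ref{speed}), all the lifted disks lie in a box
$$\{\zeta:|\re\zeta-x|\leq Chl,\ hl/2\leq\im\zeta\leq3hl\},$$
with $C$ independent of $R$. As $h\asymp Y$, we can fix $R$ so that $\chi$ maps this box into $B_n(z)$, and then fix $y_*$.

The $x_j'$ are $\gtrsim l$ apart and $e^sMl_{n+1}\leq Ml$. So a given point lies in $B_{n+1}(\gamma_j(s))$ only for a bounded number of $j$, and for $s$ in an interval of bounded length. Integrating over $s$, summing over $j$ and using (\ref{energy}), we find that $\chi^{-1}(X)$ has area $\gtrsim ph^2l^2$ in the box. By Koebe's theorem, $\dens_{B_n(z)}(X)\gtrsim p$.
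\end{proof}

\begin{corollary}\label{Cdens}
If $y_0$ is a large enough constant, then $X:=\{G\geq l_{n^*}/4\}$ has property $\mathcal P(n,y_0,c^{w(n)+1})$.
\end{corollary}

\begin{proof}
Put $w=w(n)$ and $h_s:=y_sl_{n_s}$. The inequality (\ref{bad}) fails at the indices $n_s\leq k<n_{s+1}-1$ if $s<w$, and at all $k\geq n_s$ if $s=w$. At these indices $\delta_k\lesssim\sqrt{h_sl_k}$. Their sum is therefore at most $Ch_s/\sqrt{y_s}\leq h_s/2$.

For $s=w$, apply (C) with $m$ so large that $D_m=\Delta$. If $G_{n_w}(z)\geq h_w$, then $G(z)\geq h_w/2$, so a definite part of $B_m(z)$ lies in $X$. Thus $\mathcal P(n_w,y_w,c)$ holds.

For $s<w$, put $m=n_{s+1}-1$. By (\ref{bad}), $\min(y_s/2,\log b_m)\geq\sqrt{y_s}$. For large $y_0$ we have $\sqrt{y_s}\geq y_*$ and $\exp(c\sqrt{y_s})\geq y_{s+1}$. Lemma \ref{Lstep} and then (C) give
$$\mathcal P(n_{s+1},y_{s+1},p)\ \Longrightarrow\ \mathcal P(m,y_s/2,cp)\ \Longrightarrow\ \mathcal P(n_s,y_s,c^2p).$$
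Descending induction on $s$ finishes the proof.
\end{proof}

\subsection{\bf Orbits entering a neighborhood of the pseudo-Siegel disk}
Put $p:=c^{w(n)+1}$ and $F:=F_n$. Then $f^{-1}(F)=F$, so $F$ is also invariant under $z\mapsto2c_0-z$.

Suppose that $G_n(x)=y_0l$, or that $G_n(x)\geq y_0l$ and $G(x)\leq T_n$. Then $G_n(x)\lesssim T_n$, by Lemma \ref{Ldepth} in the second case. Hence $G\leq G_n\lesssim T_n$ on $B_n(x)$. If the constant in the definition of $F_n$ is large, Corollary \ref{Cdens} gives, for all such $x$,
\begin{equation}\label{Fdens}
\dens_{B_n(x)}(F)\geq p.
\end{equation}
These disks may meet the postcritical set. So we also need pieces of $F$ outside $\ov\Delta$.

\begin{lemma}\label{Lout}
Let $z\notin\ov D$ satisfy $\dist(z,I)\leq\kappa d_I$ and $\dist(z,\partial D)\gtrsim d_I$ for some tile $I$. Then, in the hyperbolic metric of $\C\setminus\ov\Delta$, there is a disk of radius $\asymp1$, at bounded distance from $z$, in which $F$ has density $\gtrsim p$.
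\end{lemma}

\begin{proof}
For $0\leq k<q$, let $Y_k\subset\partial\Delta$ be the interval of length $l$ from $c_{-k}$ to $c_{-k-q_n}$. The points $c_{-k-q_{n+4}}$ and $c_{-k-q_n-q_{n+5}}$ cut it into three intervals. Call the middle one $M_k$, and let $|M_k|$ be the length of its lift through $\Psi$. Let $o_k\in\mathbb H$ be the top of the half-disk over this lift.

Choose $k$ so that $Y_k$ lies in the interval of $\mathfrak D_n$ corresponding to $I$. By (M2), each of its three parts corresponds to an arc of $I$ containing an arc of $\T_{n+5}$. By Lemma \ref{Lchart}, a lift of $z$ sees consecutive lifts of these three arcs with harmonic measure $\gtrsim1$ in the universal cover of $\C\setminus\ov D$. On each lifted arc, the harmonic measure in $\mathbb H$ of the interval below it is at least $1/2$. So the lift of $z$ sees three consecutive real intervals with harmonic measure $\gtrsim1$. It follows that this lift is at bounded hyperbolic distance from $o_k$, and that the two outer intervals have length $\gtrsim|M_k|$.

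By Theorem \ref{TDL}(a), the domain $2c_0-D$ is disjoint from $\ov D$. Consider the path $2c_0-\chi(x_0+isl)$, $s_1\leq s\leq y_0$, where $s_1$ is a small constant. By (\ref{layer}), its initial point satisfies the hypotheses of the lemma for the tile over $Y_0$, and the path has bounded hyperbolic length in $\C\setminus\ov\Delta$. Apply the previous paragraph at its initial point, and (\ref{Fdens}) with the symmetry of $F$ at its endpoint. We obtain a hyperbolic disk in $\mathbb H$ of radius $\asymp1$, at bounded distance from $o_0$, in which $\Psi^{-1}(F)$ has density $\gtrsim p$. We also see that the lift of $Y_0$ extends beyond that of $M_0$ by $\gtrsim|M_0|$ on both sides.

The interior of $Y_0$ contains none of $c_1,\cdots,c_{q-1}$. So (E) gives a real-symmetric univalent lift of $f^{-k}$, which carries the lift of $M_0$ to that of $M_k$. By Koebe's theorem, its derivative is $\asymp|M_k|/|M_0|$ within bounded hyperbolic distance of $o_0$. Hence it carries the disk just found, with bounded distortion, to a set of hyperbolic size $\asymp1$ at bounded distance from $o_k$. Since $f^{-1}(F)=F$, the lemma follows.
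\end{proof}

We now prove that every $z\in E_n$ is the center of a round disk in which $F$ has density $\gtrsim p$. Put
$$\mathcal N:=\ov D\cup\bigcup_IW_I(\kappa).$$
As $d_I\geq\mu_n$, the orbit of $z$ enters $\mathcal N$ if $\varepsilon\leq\kappa$. Let $x=f^t(z)$ be its first point in $\mathcal N$. By the invariance of $G$ on $\Delta$, we have $G(x)\leq T_n$.

There is a tame path starting at $x$, with disks $B_1,\cdots,B_r$, such that $\dens_{\rho B_r}(F)\gtrsim p$. If $G_n(x)\geq y_0l$, cover $B_n(x)$ by a bounded number of disks $\rho B$, with $B\subset D$ of radius $\asymp\dist(x,\partial D)$, and use (\ref{Fdens}). Otherwise, first join $x$ to a point where $G_n=y_0l$: go straight to the nearby tile if $x\notin\ov D$, and then vertically in the coordinate $\chi$.

If $t=0$, this proves the assertion. If $t\geq1$, lift the path by $f$, starting at $x':=f^{t-1}(z)\notin\mathcal N$. Let $V_i$ be the component of $f^{-1}(2\rho B_i)$ containing the $i$-th piece. Each $V_i$ is small. There are two cases.

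(1) No $V_i$ meets $\ov\Delta$. Since $\ov\Delta$ contains the whole critical orbit, the branch of $f^{-t}$ sending $x$ to $z$ continues univalently to each $2\rho B_i$ along the path. By Koebe's theorem, it has bounded distortion along the chain of disks $\rho B_i$. This gives the required disk about $z$.

(2) Some $V_i$ meets $\ov\Delta$. Follow a path through $V_1,\cdots,V_i$ from $x'$ to $\ov\Delta$, and stop at its first point $x''$ in the closure of some $W_I(\kappa)$. By (S), the hyperbolic distance from $x'$ to $x''$ in $\C\setminus\ov\Delta$ is bounded. Moreover, $x''$ satisfies the hypotheses of Lemma \ref{Lout}. So $x'$ is joined to a disk in which $F$ has density $\gtrsim p$ by a bounded chain of round disks of comparable radii, whose doubles avoid $\ov\Delta$. Pull this chain back by $f^{t-1}$ and apply Koebe's theorem as in case (1).

Thus the Hardy--Littlewood maximal function of the indicator of $F_n$ is $\gtrsim p$ on $E_n$. The weak type inequality gives $\area(E_n)\lesssim p^{-1}\area(F_n)$. This proves Proposition \ref{P1}.

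\section{The proof of Theorem \ref{T2}}
We modify the construction of Siegel Julia sets of positive area in \cite{BC}. The new step lets the Siegel disk reach toward the critical point at almost no cost in area.

For a Brjuno number $\alpha$, let $\phi_\alpha:\B(0,r_\alpha)\to\Delta_\alpha$ be the linearizing map with $\phi_\alpha'(0)=1$. For other $\alpha$ put $r_\alpha=0$. For $0<\rho\leq r_\alpha$, put $\Delta_\alpha(\rho):=\phi_\alpha(\B(0,\rho))$, and let $L_\alpha(\rho)$ be the set of points of $K_\alpha$ whose orbits avoid $\Delta_\alpha(\rho)$. Let $c_\alpha$ be the critical point and $\Lambda_\alpha$ the postcritical set.

Fix a sufficiently large $N$. Let $\mathrm{HT}$ be the set of irrational $\alpha$ with all $a_n\geq N$, and let $\mathcal S\subset\mathrm{HT}$ consist of those of bounded type. We use four known results.
\begin{itemize}
\item[(i)] Let $\alpha\in\mathcal S$, $0<\rho<\rho'<r_\alpha$ and $\epsilon>0$. Then there is $\alpha'\in\mathcal S$ with $|\alpha'-\alpha|<\epsilon$, $\rho<r_{\alpha'}<(1+\epsilon)\rho'$ and $\area L_{\alpha'}(\rho)\geq(1-\epsilon)\area L_\alpha(\rho)$ \cite[Proposition 19]{BC}.
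\item[(ii)] For Brjuno $\alpha\in\mathrm{HT}$, the set $\Lambda_\alpha$ has zero area \cite{Che13}. The compact set $\Lambda_\alpha\cup\Delta_\alpha$ depends upper semicontinuously on $\alpha\in\mathrm{HT}$ \cite{Che19}.
\item[(iii)] For irrational $\alpha$, there is a full continuum $H_\alpha$, containing $0$ and $c_\alpha$, which $P_\alpha$ maps homeomorphically onto itself \cite{DL}. It contains $\Lambda_\alpha\supset\partial\Delta_\alpha$, and hence $\Delta_\alpha$.
\item[(iv)] For Brjuno $\alpha\in\mathrm{HT}$, $\partial\Delta_\alpha$ is a Jordan curve. It contains $c_\alpha$ if and only if $\alpha$ is a Herman number \cite{SY}.
\end{itemize}

If $\alpha_i\to\alpha$ and $r_{\alpha_i}\geq\rho>0$, then compactness of univalent maps gives $r_\alpha\geq\rho$, and $\phi_{\alpha_i}\to\phi_\alpha$ locally uniformly on $\B(0,\rho)$. In particular $\alpha$ is irrational, and $r_\alpha$ is upper semicontinuous. Escaping and landing in $\Delta_\alpha(\rho)$ both persist under such perturbations, so
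\begin{equation}\label{usc}
\area L_\alpha(\rho)\geq\limsup_{i\to\infty}\area L_{\alpha_i}(\rho).
\end{equation}

\begin{lemma}\label{Lreach}
Let $\alpha\in\mathcal S$, $0<\rho<r_\alpha$, $\area L_\alpha(\rho)>a>0$ and $\delta>0$. Then there are $\alpha'\in\mathcal S$ and $\rho'\geq\rho$ such that
$$|\alpha'-\alpha|<\delta,\quad\rho'<r_{\alpha'}<\rho'+\delta,\quad\area L_{\alpha'}(\rho')>a,\quad\dist(c_{\alpha'},\Delta_{\alpha'}(\rho'))\leq\delta.$$
\end{lemma}

\begin{proof}
Choose $a'$ with $a<a'<\area L_\alpha(\rho)$. Applying (i) repeatedly, we get $\beta_i\in\mathcal S$ within $\delta$ of $\alpha$, with $r_{\beta_i}>\rho$, $r_{\beta_i}\to\rho$ and $\area L_{\beta_i}(\rho)>a'$. Take the steps so short that $\beta_i$ converges to some $\beta$ with $r_\beta\leq r_{\beta_i}+1/i$ for all $i$. Then $r_\beta=\rho$ and $\beta\in\mathrm{HT}$.

Since $\beta_i$ is of bounded type, $c_{\beta_i}\in\partial\Delta_{\beta_i}$. So there is a least $\rho_i\in[\rho,r_{\beta_i})$ with $\dist(c_{\beta_i},\Delta_{\beta_i}(\rho_i))\leq\delta$. The invariant ring
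$$A_i:=\Delta_{\beta_i}(\rho_i)\setminus\Delta_{\beta_i}(\rho),$$
which may be empty, avoids $\B(c_{\beta_i},\delta)$. It suffices to show that the set of points whose orbits meet $A_i$ has area tending to zero. Then $(\alpha',\rho')=(\beta_i,\rho_i)$ works for large $i$.

By (ii), $A_i$ eventually lies in any neighborhood of $\Lambda_\beta\cup\Delta_\beta$. Since $r_\beta=\rho$, it eventually avoids any compact subset of $\Delta_\beta$. As $\area(\Lambda_\beta)=0$, we get $\area(A_i)\to0$.

Write $f_i=P_{\beta_i}$. Then $f_i^{-1}(A_i)=A_i\cup A_i'$, where $A_i':=2c_{\beta_i}-A_i$. The sets $A_i'$ accumulate only on the compact set $(2c_\beta-H_\beta)\setminus\B(c_\beta,\delta)$. This set is disjoint from $H_\beta$, because $P_\beta$ is injective on $H_\beta$. Since $H_\beta$ is full, there is a domain $W\Subset\C\setminus H_\beta$ containing both this compact set and $B:=\B(10,1)$. By (ii), a fixed neighborhood of $\ov W$ avoids $\Lambda_{\beta_i}$ for large $i$. By Koebe's theorem, the function
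$$x\longmapsto\sum_{f_i^t(z)=x}|(f_i^t)'(z)|^{-2}$$
varies on $W$ by a factor bounded independently of $i$ and $t$. Hence
$$\sum_{t\geq0}\area f_i^{-t}(A_i')\leq C\area(A_i')\sum_{t\geq0}\area f_i^{-t}(B).$$
The sets $f_i^{-t}(B)$ are pairwise disjoint and lie in $\B(0,11)$. So the right side tends to zero, as required.
\end{proof}

Start with any $\alpha_0\in\mathcal S$, any $0<\rho_0<r_{\alpha_0}$, and any $a$ with $0<a<\area L_{\alpha_0}(\rho_0)$. Apply Lemma \ref{Lreach} repeatedly, with numbers $\delta_i\to0$, to obtain pairs $(\alpha_i,\rho_i)$ with $\rho_i$ nondecreasing. Choose $u_i\in\B(0,\rho_i)$ with $|\phi_{\alpha_i}(u_i)-c_{\alpha_i}|<2\delta_i$. If each $\delta_{i+1}$ is small enough in terms of the earlier choices, then $\alpha_i$ converges to some $\alpha\in\mathrm{HT}$ such that, for every $i\geq1$,
$$\rho_i\leq r_\alpha\leq\rho_i+2\delta_i,\qquad|\phi_\alpha(u_i)-c_\alpha|\leq3\delta_i.$$

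The second inequality shows that $c_\alpha\in\partial\Delta_\alpha$. By (iv), $\alpha$ is a Herman number and $\partial\Delta_\alpha$ is a Jordan curve. The first shows that $\Delta_\alpha=\bigcup_i\Delta_\alpha(\rho_i)$. Every bounded Fatou component eventually maps to $\Delta_\alpha$, so $J_\alpha$ is the decreasing intersection of the sets $L_\alpha(\rho_i)$. For $j\geq i$ we have $\area L_{\alpha_j}(\rho_i)>a$, so (\ref{usc}) gives $\area L_\alpha(\rho_i)\geq a$. Therefore $\area(J_\alpha)\geq a$, and Theorem \ref{T2} is proved.

\end{document}
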